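\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Dy}{\mathcal{D}}
\newcommand{\Cr}{\mathcal{T}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Wo}{\mathring{W}}
\newcommand{\Frloc}{F_{p,q}^{s,\mathrm{rloc}}(\Om)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Solenoidal Sobolev spaces on arbitrary domains]{Hardy inequalities and density theorems for solenoidal Sobolev spaces on arbitrary domains}
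\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zero boundary values in a Sobolev space can be imposed by asking the traces to vanish or by taking the closure of the test functions. For scalar functions both definitions agree on every open set. For divergence-free vector fields in $W^1_2$ their agreement is equivalent to the uniqueness of weak solutions of the Stokes problem. On bounded domains it has been known only under assumptions on the boundary.

We remove these assumptions. Let $n\geq 2$ and $2\leq p<\infty$. On every open set $\Om\subset\R^n$ of finite measure, the smooth solenoidal fields with compact support are dense in the solenoidal fields of $\Wo^1_p(\Om)^n$. More generally, it suffices that $|\Om\cap B_R|=O(R^{p/(p-1)})$, and this exponent is best possible. For $p=2$ all open subsets of the plane are included. The proof combines a Hardy inequality which has no exceptional cases with a construction of flows around obstacles from straight segments.
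\end{abstract}

\maketitle

\section{Introduction}

A basic question about a function space on a domain $\Om\subset\R^n$ is whether every element with vanishing boundary values is a limit of test functions. Triebel \cite[Section 6.1]{Tri08} uses assertions of this kind to split function spaces on cellular domains into interior and boundary parts, and so obtains wavelet bases. The method is tied to Hardy's inequality, which is false for certain exceptional parameters. The first example is $W^1_2$ near a plane of codimension two.

Scharf \cite[Theorems 3.19 and 3.20]{Sch13} treated the exceptional cases by adding the missing weighted norm to the space. An element of such a reinforced space on $\R^n\setminus\R^l$ has vanishing traces exactly when it belongs to the refined localization space, in which the test functions are dense. For scalar functions one can also do without Hardy's inequality. The spectral synthesis theorems of Hedberg, Wolff and Netrusov describe the closure of $D(\Om)$ in terms of traces for every open set, see \cite{HW83}, \cite{AH96} and \cite{HN07}.

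This paper deals with the same question for solenoidal vector fields, where multiplication by a cut-off function is no longer permitted. Let $J_p(\Om)$ be the closure in $W^1_p$ of the divergence-free fields in $D(\Om)^n$, and let
\begin{align*}
 \hat J_p(\Om)=\{u\in\Wo^1_p(\Om)^n:\dv u=0\}.
\end{align*}
The problem is whether $J_p(\Om)=\hat J_p(\Om)$. For $p=2$ and bounded $\Om$ it asks whether the Stokes system
\begin{align*}
 -\Delta u+\nabla\pi=0,\qquad \dv u=0,\qquad u\in\Wo^1_2(\Om)^n
\end{align*}
has only the solution $u=0$.

The equality is classical for bounded Lipschitz domains, see \cite{Lio69} and \cite{Tem77}. Heywood \cite{Hey76} pointed out in 1976 that it cannot be taken for granted, and he disproved it for an unbounded domain consisting of two half spaces joined by an aperture. Further classes of domains were studied by Ladyzhenskaya and Solonnikov \cite{LS76} and by Bogovski\u{\i} \cite{Bog79}. An account is given in \cite[Section III.4]{Gal11}. The usual proofs rest on a bounded right inverse of the divergence. It exists on John domains \cite{ADM06}, but it may fail to exist on a domain with a single cusp. In the plane one can use stream functions and spectral synthesis instead, see \v{S}ver\'ak \cite{Sve93} and Del Nin and Wu \cite{DW24}. The latter paper treats bounded planar domains if $p>2$ and $|\partial\Om|=0$, or if $p\leq2$ and the complement splits into finitely many closed sets which are connected or Ahlfors regular. To our knowledge the problem has remained open for general bounded domains, even for $n=p=2$.

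We solve it for all $n\geq2$ and $2\leq p<\infty$. In Theorem \ref{main} we show: \textit{Let $\Om\subset\R^n$ be an arbitrary open set. Then every $u\in\hat J_p(\Om)$ with
\begin{align*}
 \liminf_{R\to\infty}\frac1R\int_{R<|x|<2R}|u(x)|\,dx=0
\end{align*}
belongs to $J_p(\Om)$.} Thus a difference between the two spaces can only come from infinity, however irregular the boundary is. In particular, $J_p(\Om)=\hat J_p(\Om)$ for every open set of finite measure, and $J_2(\Om)=\hat J_2(\Om)$ for every open subset of $\R^2$. Corollary \ref{growth} gives the optimal power of volume growth and Corollary \ref{stokes} the uniqueness theorem for the Stokes problem.

The starting point is Theorem \ref{rloc}. It proves the density in the refined localization spaces $\Frloc$ with $s\geq1$, where a Hardy inequality is part of the norm. For $1<p<2$ this is all we obtain. To pass to Sobolev spaces without reinforcement we need two further tools.

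The first is a Hardy inequality which holds on every domain, Lemma \ref{hardy}. The Whitney cubes of $\Om$ are replaced by a family of cubes which depends on $u$. These cubes may be nested, and they may meet the complement of $\Om$.

The second tool, Proposition \ref{flow}, transports mass across such a cube without touching the complement. We superpose polygonal paths and discard those along which the gradient of a cut-off function has a large integral. Integration along segments gains half a derivative in $L_2$, discarding paths preserves this half derivative, and the superposition gains another half. So the resulting field is in $W^1_2$. Superpositions of curves are familiar from Bogovski\u{\i}'s formula and from \cite{Smi93}. The gain of half a derivative is the velocity averaging effect of \cite{GLPS88}. Our use of positive sums of bumps as majorants follows \cite{HW83} and \cite{HN07}, and the condition at infinity is the one in Karp's divergence theorem \cite{Kar81}.

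\section{Preliminaries}

Let $n\geq2$. A domain is a non-empty open subset of $\R^n$, not necessarily connected. All functions are real-valued. We write $B_R=\{x:|x|<R\}$, $p'=p/(p-1)$, and $\|f|X\|$ for the norm of $f$ in $X$, also if $f$ is vector-valued. For $t>0$ and $S\subset\R^n$ let
\begin{align*}
 [f]_{t,S}:=t^{-1}\|f|L_p(S)\|+\|\nabla f|L_p(S)\|,\qquad [f]_t:=[f]_{t,\R^n}.
\end{align*}
The notation $A\lesssim B$ means $A\leq CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. Unless stated otherwise, the constants depend only on $n$, the exponents and fixed auxiliary functions.

\subsection{Cubes, maximal functions and potentials}
Cubes have sides parallel to the axes. The side length of $Q$ is $\ell_Q$, and $\lambda Q$ is the concentric cube of side length $\lambda\ell_Q$. We put $Q^*:=16Q$ and
\begin{align*}
 f_Q:=\frac1{|Q|}\int_Qf,\qquad \langle f\rangle_{Q,r}:=\big((|f|^r)_Q\big)^{1/r},\qquad M_rf(x):=\sup_{Q\ni x}\langle f\rangle_{Q,r}.
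\end{align*}
The operator $M_r$ is of weak type $(r,r)$ and bounded on $L_p(\R^n)$ for $p>r$. For each cube $Q$ we fix a Lipschitz function $b_Q$ with $1_Q\leq b_Q\leq1_{2Q}$ and $|\nabla b_Q|\leq2/\ell_Q$.

For $j\in\N_0$ let $\Dy_j$ be the set of half-open dyadic cubes of side length $2^{-j}$, and let $\Dy=\bigcup_j\Dy_j$. We call $Q\in\Dy_j$ and $Q'\in\Dy_{j'}$ \emph{neighbours} if $|j-j'|\leq1$ and $2Q\cap2Q'\neq\emptyset$. Then $2Q'\subset Q^*$. Each cube is a neighbour of itself and has boundedly many neighbours.

For $\nu\geq0$ let $I\nu(x):=\int|x-y|^{1-n}\nu(y)\,dy$.

\begin{Proposition}[Muckenhoupt, Wheeden]\label{MW}
Let $1<p<\infty$ and $0\leq\nu\in L_1(\R^n)$. Let $\nu^{\#}(x)$ be the supremum of $\ell_P\nu_P$ over the dyadic cubes $P\ni x$ of all sizes. Then $\|I\nu|L_p(\R^n)\|\lesssim\|\nu^{\#}|L_p(\R^n)\|$.
\end{Proposition}
\begin{proof}
With arbitrary cubes this is proved in \cite{MW74}, see also \cite[Theorem 3.6.1]{AH96}. Each cube $Q$ lies in $3P$ for a dyadic cube $P$ with $\ell_P\nu_P\gtrsim\ell_Q\nu_Q$. Hence the two maximal functions have comparable $L_p$-norms.
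\end{proof}

\subsection{Function spaces on domains}
\begin{Definition}
Let $\Om$ be a domain and $1<p<\infty$. Let $D(\Om)$ be the space of smooth functions with compact support in $\Om$, and $\Wo^1_p(\Om)$ its closure in $W^1_p(\R^n)$. We set
\begin{align*}
 D_\sigma(\Om):=\{w\in D(\Om)^n:\dv w=0\},\qquad \hat J_p(\Om):=\{u\in\Wo^1_p(\Om)^n:\dv u=0\}.
\end{align*}
The closure of $D_\sigma(\Om)$ in $W^1_p(\R^n)^n$ is denoted by $J_p(\Om)$.
\end{Definition}

\begin{Remark}
An $f\in W^1_p(\R^n)$ belongs to $\Wo^1_p(\Om)$ if and only if its quasi-continuous representative vanishes on $\R^n\setminus\Om$ outside a set of $p$-capacity zero, see \cite[Theorem 9.1.3]{AH96}. In this case $\nabla f=0$ a.e.\ outside $\Om$. So $\hat J_p(\Om)$ consists of the solenoidal fields in $W^1_p(\R^n)^n$ whose trace on $\R^n\setminus\Om$ vanishes.
\end{Remark}

\begin{Proposition}[Existence of a pressure]\label{rham}
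Let $\Lambda\in D'(\Om)^n$ vanish on $D_\sigma(\Om)$. Then there is a $\pi\in D'(\Om)$ with $\Lambda(w)=\pi(\dv w)$ for all $w\in D(\Om)^n$. If $\Lambda$ is a bounded functional on $W^1_p(\R^n)^n$, $1<p<\infty$, then $\pi\in L_{p',\mathrm{loc}}(\Om)$, and the identity holds for all $w\in W^1_p(\R^n)^n$ with compact support in $\Om$.
\end{Proposition}
\begin{proof}
Apply de Rham's theorem \cite[Chapter I, Proposition 1.1]{Tem77} and \cite[Lemma II.2.2.1]{Soh01} on each component of $\Om$. The last assertion follows by mollification.
\end{proof}

\begin{Definition}
Let $\Om\neq\R^n$ be a domain and $\delta(x):=\min(1,\dist(x,\partial\Om))$. Let $Q_i$, $i\in\N$, be the maximal cubes in $\Dy$ with $\dist(Q_i,\R^n\setminus\Om)\geq100n\,\ell_{Q_i}$, and write $\ell_i=\ell_{Q_i}$. Let $\varrho_i$ be a smooth resolution of unity on $\Om$ with $\supp\varrho_i\subset2Q_i$ and $|D^\alpha\varrho_i|\leq c_\alpha\ell_i^{-|\alpha|}$. Let $1\leq p,q<\infty$ and $s>0$, and abbreviate the Triebel-Lizorkin space $F^s_{p,q}(\R^n)$ by $F$. The refined localization space $\Frloc$ consists of all $f\in D'(\Om)$ with
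\begin{align*}
 \|f|\Frloc\|:=\Big(\sum_i\|\varrho_if|F\|^p\Big)^{1/p}<\infty.
\end{align*}
\end{Definition}

\begin{Remark}\label{rlocfacts}
The cubes $Q_i^*$ have bounded overlap and $\delta\sim\ell_i$ on $Q_i^*$. If $2Q_i$ meets $2Q_k$, then $Q_i$ and $Q_k$ are neighbours. For $f$ supported in $Q_i^*$ one has the homogeneity property $\|f(\ell_i\cdot)|F\|\sim\ell_i^{s-n/p}\|f|F\|$, see \cite[Theorem 2.11]{Tri08}. Hence smooth functions adapted to $Q_i^*$ are uniformly bounded multipliers for such $f$, and
\begin{align}\label{synth}
 \Big\|\sum_if_i\,\Big|\Frloc\Big\|^p\lesssim\sum_i\|f_i|F\|^p\qquad\text{if }\supp f_i\subset Q_i^*.
\end{align}
The Hardy inequality $\|\delta^{-s}f|L_p(\Om)\|\lesssim\|f|\Frloc\|$ is part of \cite[Proposition 3.13]{Sch13}.
\end{Remark}

\section{Density theorems for solenoidal function spaces}

\subsection{Basic notation}
We fix an even function $0\leq\ph\in D(B_{1/2})$ with integral $1$ and put $\ph_j:=2^{jn}\ph(2^j\cdot)$. For $z\in Q\in\Dy_j$ let $\ph_{Q,z}:=\ph_j(\cdot-z)$. This function is supported in $2Q$.

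For $x,y\in\R^n$ let $[x,y]$ be the vector measure given by arc length on the segment from $x$ to $y$, multiplied by the unit tangent. Its divergence is the unit mass at $x$ minus the unit mass at $y$. For $h\in L_1(\R^n)$ and for compactly supported $k\in L_1(\R^{2n})$ we define
\begin{align*}
 Xh(x,y):=|x-y|\int_0^1h(x+\tau(y-x))\,d\tau,\qquad Yk:=\iint k(x,y)\,[x,y]\,dx\,dy.
\end{align*}
The measure $Yk$ is the integrable vector field
\begin{align}\label{Yform}
\begin{split}
 Yk(\zeta)&=\int_{\R^n}w\int_0^1k(\zeta-\tau w,\zeta-\tau w+w)\,d\tau\,dw\\
 &=\int_{S^{n-1}}\omega\int_0^\infty\!\!\int_0^\infty k(\zeta-\alpha\omega,\zeta+\beta\omega)\,(\alpha+\beta)^{n-1}\,d\alpha\,d\beta\,d\omega.
\end{split}
\end{align}
It is smooth if $k$ is smooth. If $\mu,\mu'$ are compactly supported probability densities, then $\dv Y(\mu\otimes\mu')=\mu-\mu'$. For $h\geq0$ and $R_0>0$ polar coordinates give
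\begin{align}\label{segment}
 \int_{|y-x|\leq R_0}Xh(x,y)\,dy\leq R_0^n\int_{|y-x|\leq R_0}\frac{h(y)}{|x-y|^{n-1}}\,dy.
\end{align}
So the left-hand side is at most $R_0^nIh(x)$, and its integral over $x$ is $\lesssim R_0^{n+1}\|h|L_1(\R^n)\|$.

For a function of several points of $\R^n$, we denote by $\Delta_a$ the difference under the simultaneous translation of all points by $a$. For instance, $\Delta_ak(x,y)=k(x+a,y+a)-k(x,y)$. Both $X$ and $Y$ commute with $\Delta_a$.

\subsection{The density theorem for refined localization spaces}
The next theorem is not used later on, but its proof is the model for that of Theorem \ref{main}.

\begin{Theorem}\label{rloc}
Let $\Om$ be a domain of finite measure, $1\leq p,q<\infty$ and $s\geq1$. Then $D_\sigma(\Om)$ is dense in $\{u\in\Frloc^n:\dv u=0\}$.
\end{Theorem}
\begin{proof}
Let $u$ be such a field and let $\Lambda$ be a bounded functional on $\Frloc^n$ which vanishes on $D_\sigma(\Om)$. We have to show $\Lambda(u)=0$. By mollification, $\Lambda$ vanishes on all solenoidal fields in $F^n$ with compact support in $\Om$. We consider the pairs $(i,k)$ with $2Q_i\cap2Q_k\neq\emptyset$ and put
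\begin{align*}
 f_{ik}:=u\cdot(\varrho_k\nabla\varrho_i-\varrho_i\nabla\varrho_k),\qquad \Phi_{ik}:=\int f_{ik}.
\end{align*}
Both are antisymmetric. Furthermore, $\sum_kf_{ik}=\dv(\varrho_iu)$ and hence $\sum_k\Phi_{ik}=0$. By the Hardy inequality, $s\geq1$ and $|\Om|<\infty$,
\begin{align}\label{finiteflux}
 \sum_{i,k}|\Phi_{ik}|\lesssim\int_\Om\delta^{-1}|u|<\infty.
\end{align}
Let $\mu_i=\ph_{Q_i,z_i}$ for some $z_i\in Q_i$ and $W_{ik}=Y(\mu_i\otimes\mu_k)$. By Proposition \ref{rham} there are numbers $c_i$ with $\Lambda(W_{ik})=c_i-c_k$. Bogovski\u{\i}'s operator on a cube inverts the divergence for data with mean zero, preserves compact support in the open cube and is bounded in the norm of $F$, see \cite{CM10}. Applying it on $Q_i^*$ for $i<k$, we get fields $w_{ik}=-w_{ki}$ with
\begin{align*}
 \dv w_{ik}=f_{ik}-\tfrac12\Phi_{ik}(\mu_i+\mu_k).
\end{align*}
After scaling $Q_i$ to unit size, Remark \ref{rlocfacts} yields
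\begin{align*}
 \|w_{ik}|F\|+\|\Phi_{ik}W_{ik}|F\|\lesssim\|\varrho_iu|F\|+\|\varrho_ku|F\|.
\end{align*}
By \eqref{synth}, used with arbitrary signs, the series $\sum\Lambda(w_{ik})$ and $\sum\Phi_{ik}(c_i-c_k)$ converge absolutely. The first one is zero by antisymmetry. The field $\varrho_iu-\sum_k(w_{ik}-\frac12\Phi_{ik}W_{ik})$ is solenoidal and has compact support in $\Om$. Summing over $i$ we obtain
\begin{align*}
 \Lambda(u)=-\frac12\sum_{i,k}\Phi_{ik}(c_i-c_k).
\end{align*}
If $c_i$ is replaced by $\max(-\lambda,\min(\lambda,c_i))$, this sum is zero by \eqref{finiteflux} and $\sum_k\Phi_{ik}=0$. Dominated convergence for $\lambda\to\infty$ finishes the proof.
\end{proof}

\begin{Remark}
Let $1<p<\infty$ and $|\Om|<\infty$. If $\|\delta^{-1}f|L_p(\Om)\|\leq c\,\|f|W^1_p(\R^n)\|$ holds on $D(\Om)$, then $\Wo^1_p(\Om)=F^{1,\mathrm{rloc}}_{p,2}(\Om)$ and therefore $J_p(\Om)=\hat J_p(\Om)$. For $p\leq n$ this inequality fails on many domains, and then the Whitney cubes are too small for the argument above.
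\end{Remark}

\subsection{Flows around obstacles}
From now on let $2\leq p<\infty$. We fix exponents $r_0<r<p$, where $r_0=1$ if $p=2$ and $r_0>2$ if $p>2$.

\subsubsection{Integrals along segments}
Let $R_0>0$ and $Z=\{(x,y)\in\R^{2n}:|x-y|\leq R_0\}$. We put
\begin{align*}
 \|k|\Hh\|^2:=\|k|L_2(Z)\|^2+\int_{|a|<1}\|\Delta_ak|L_2(Z)\|^2\,\frac{da}{|a|^{n+1}}.
\end{align*}

\begin{Lemma}\label{half}
Let $h\in L_2(\R^n)$ have compact support and let $k$ have compact support in $Z$. Then, with constants depending on $R_0$,
\begin{align*}
 \|Xh|\Hh\|\lesssim\|h|L_2(\R^n)\|\qquad\text{and}\qquad\|Yk|W^1_2(\R^n)\|\lesssim\|k|\Hh\|.
\end{align*}
\end{Lemma}
\begin{proof}
Let $\hat k(\xi,w)$ be the Fourier transform of $x\mapsto k(x,x+w)$. By Plancherel's theorem,
\begin{align*}
 \|k|\Hh\|^2\sim\int_{|w|\leq R_0}\int_{\R^n}(1+|\xi|)\,|\hat k(\xi,w)|^2\,d\xi\,dw.
\end{align*}
The function $\Sigma(t)=\int_0^1e^{i\tau t}\,d\tau$ satisfies $|\Sigma(t)|\leq\min(1,2/|t|)$. Hence
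\begin{align*}
 \int_{|w|\leq R_0}|\Sigma(w\cdot\xi)|^2\,dw\lesssim(1+|\xi|)^{-1}.
\end{align*}
The first estimate now follows from $\widehat{Xh}(\xi,w)=|w|\,\Sigma(w\cdot\xi)\,\hat h(\xi)$. By \eqref{Yform} we have $\widehat{Yk}(\xi)=\int w\,\Sigma(-w\cdot\xi)\,\hat k(\xi,w)\,dw$. The Cauchy-Schwarz inequality gives $|\widehat{Yk}(\xi)|^2\lesssim(1+|\xi|)^{-1}\int|\hat k(\xi,w)|^2\,dw$, and this is the second estimate.
\end{proof}

For $p>2$ the following majorant takes the place of this lemma.

\begin{Lemma}\label{majorant}
Let $Q_0=[0,1)^n$ and $0\leq v\in W^1_p(Q_0)$. There are $\tilde v\in W^1_1(Q_0)$ and $h\geq0$, vanishing outside $4Q_0$, such that $v\leq\tilde v$ and $|\nabla\tilde v|\leq h$ a.e.\ in $Q_0$, and
\begin{align*}
 \|\tilde v|L_1(Q_0)\|+\|h|L_1(\R^n)\|\lesssim\|v|W^1_{r_0}(Q_0)\|.
\end{align*}
If $p=2$, then $\|h|L_2(\R^n)\|\lesssim\|v|W^1_2(Q_0)\|$. If $p>2$, then $h\in W^1_1(\R^n)$ and
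\begin{align*}
 \|I(h+|\nabla h|)\,|L_p(\R^n)\|\lesssim\|v|W^1_p(Q_0)\|.
\end{align*}
\end{Lemma}
\begin{proof}
For $p=2$ take $\tilde v=v$ and $h=|\nabla v|1_{Q_0}$. Let $p>2$ and choose $\vartheta$ with $1/(r_0-1)<\vartheta<1$. Put $f=(v+|\nabla v|)1_{Q_0}$ and $a(P)=\langle f\rangle_{P,r_0}$. Let $\mathcal R$ be the set of dyadic cubes $P\subset Q_0$ with $\ell_P^\vartheta a(P)\geq\ell_R^\vartheta a(R)$ for all dyadic $R$ with $P\subset R\subset Q_0$.

If $P\subset Q_0$ is any dyadic cube and $R$ is the smallest cube of $\mathcal R$ containing it, then $\ell_Pa(P)\leq(\ell_P/\ell_R)^{1-\vartheta}\ell_Ra(R)$. Hence Poincar\'e's inequality gives, for a.e.\ $x\in Q_0$,
\begin{align*}
 v(x)\lesssim\sum_{x\in P\subset Q_0}\ell_Pa(P)\lesssim\sum_{x\in P\in\mathcal R}\ell_Pa(P).
\end{align*}
With a suitable constant $C$ we set
\begin{align*}
 \tilde v=C\sum_{P\in\mathcal R}\ell_Pa(P)b_P,\qquad h=2C\sum_{P\in\mathcal R}a(P)b_{2P},\qquad\nu=\sum_{P\in\mathcal R}\frac{a(P)}{\ell_P}1_P.
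\end{align*}
The series for $\tilde v$, $h$ and their gradients are dominated termwise by a multiple of $\sum_{\mathcal R}\ell_P^{-1}a(P)1_{4P}$, and $I1_{4P}\lesssim I1_P$. So it remains to prove
\begin{align}\label{nu}
 \|\nu|L_1(\R^n)\|\lesssim a(Q_0)\qquad\text{and}\qquad\|I\nu|L_p(\R^n)\|\lesssim\|f|L_p(\R^n)\|.
\end{align}
Let $R\subset Q_0$ be dyadic. The cubes $P\in\mathcal R$ with $P\subset R$ and $\ell_P=2^{-i}\ell_R$ satisfy $a(P)\geq2^{i\vartheta}a(R)$ and $\sum a(P)^{r_0}|P|\leq a(R)^{r_0}|R|$. Thus $\sum a(P)|P|\leq2^{-i\vartheta(r_0-1)}a(R)|R|$ for these cubes, and
\begin{align*}
 \ell_R\nu_R\leq\sum_{R\subsetneq P\subset Q_0}\frac{\ell_R}{\ell_P}a(P)+a(R)\sum_{i\geq0}2^{i(1-\vartheta(r_0-1))}\lesssim\max_{R\subset P\subset Q_0}a(P).
\end{align*}
The case $R=Q_0$ is the first part of \eqref{nu}. Taking also the cubes $R\supset Q_0$ into account, we get
\begin{align*}
 \nu^{\#}(x)\lesssim M_{r_0}f(x)+a(Q_0)(1+|x|)^{1-n}.
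\end{align*}
Since $p>r_0$ and $p(n-1)>n$, Proposition \ref{MW} gives the second part.
\end{proof}

\subsubsection{Construction of the flows}
The constant $\eps_0\in(0,\frac12)$ in the next definition depends only on $n$ and the exponents. It is fixed in the proof of Proposition \ref{flow}.

\begin{Definition}
An \emph{obstacle} on $Q\in\Dy$ is a function $0\leq v\in W^1_p(Q^*)$ with
\begin{align*}
 \big\langle v+\ell_Q|\nabla v|\big\rangle_{Q^*,r_0}\leq\eps_0.
\end{align*}
Its \emph{free set} is $E(v):=\{x\in Q^*:v(x)<1\}$.
\end{Definition}

No smallness is required in $W^1_p$. This will be essential in Lemma \ref{obst}.

\begin{Proposition}\label{flow}
To each obstacle $v$ on a cube $Q\in\Dy$ and each $z\in Q$ one can assign a bounded probability density $\mu_{v,z}$, vanishing a.e.\ outside $E(v)$, such that the following holds. Let $v,v'$ be obstacles on neighbours $Q,Q'$, let $z\in Q$, $z'\in Q'$, and put $t=\ell_Q$ and $W^0=Y(\ph_{Q,z}\otimes\ph_{Q',z'})$. Then there is a field $W\in W^1_p(\R^n)^n$ with
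\begin{itemize}
\item[(i)] $\dv W=\mu_{v,z}-\mu_{v',z'}$,
\item[(ii)] $W=0$ a.e.\ outside $Q^*\cap(E(v)\cup E(v'))$,
\item[(iii)] $[W-W^0]_t\lesssim t^{1-n}\big([v]_{t,Q^*}+[v']_{t,Q'^*}\big)$.
\end{itemize}
The density $\mu_{v,z}\in L_\infty(\R^n)$ depends continuously on $z$, and $W\in W^1_p(\R^n)^n$ depends weakly continuously on $(z,z')$.
\end{Proposition}

\begin{proof}
\textit{First step: The densities.} We apply Lemma \ref{majorant}, transferred from $Q_0$ to $Q^*$ by translation and dilation. This gives $\tilde v\geq v$ and $h\geq|\nabla\tilde v|$ on $Q^*$. Let $\chi(\tau)=\max(0,1-2\tau)$ for $\tau\geq0$. With a constant $A\geq2$ we put
\begin{gather*}
 G=Xh,\qquad\Gamma(x)=\frac1{|Q|}\int_{|y-x|\leq16\sqrt n\,\ell_Q}G(x,y)\,dy,\qquad\theta=\chi(A\Gamma),\\
 \kappa=\int\theta\,\ph_{Q,z},\qquad\mu_{v,z}=\kappa^{-1}\theta\,\ph_{Q,z}.
\end{gather*}
By \eqref{segment} and Lemma \ref{majorant} we have $\tilde v_{Q^*}\lesssim\eps_0$ and $0\leq1-\kappa\leq2A\int\Gamma\ph_{Q,z}\lesssim A\eps_0$. The constant $A$ is chosen in the next step, independently of $\eps_0$. After that we take $\eps_0$ so small that $\kappa\geq\frac12$ and $\tilde v_{Q^*}\leq\frac14$.

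\textit{Second step: The field.} By scaling we may assume $t=1$. Objects belonging to $v'$ carry a prime. Let
\begin{align*}
 \Theta(x,x')=\int\ph_{Q,z}(y)\,\chi(G(x,y))\,\chi(G'(x',y))\,dy.
\end{align*}
For $x\in2Q$ and $x'\in2Q'$ we have $1-\Theta(x,x')\lesssim\Gamma(x)+\Gamma'(x')$. We fix $A$ so large that $\Theta(x,x')\geq\frac12$ for all such points with $\theta(x)\theta'(x')>0$. Now let
\begin{align*}
 k^0(x,y,x')&=\ph_{Q,z}(x)\,\ph_{Q,z}(y)\,\ph_{Q',z'}(x'),\\
 \Psi(x,y,x')&=\frac{\theta(x)\,\theta'(x')\,\chi(G(x,y))\,\chi(G'(x',y))}{\kappa\,\kappa'\,\max(\frac12,\Theta(x,x'))},\qquad k=k^0\Psi,\\
 W&=\iiint k(x,y,x')\,\big([x,y]+[y,x']\big)\,dx\,dy\,dx'.
\end{align*}
Then $\int k\,dy=\mu_{v,z}(x)\mu_{v',z'}(x')$, which proves (i). If $k$ is replaced by $k^0$, the first segment cancels by symmetry and we obtain $W^0$. Hence
\begin{align}\label{WminusW0}
 W-W^0=Yk_1+Yk_2,
\end{align}
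where $k_1(x,y)=\int(k-k^0)\,dx'$ and $k_2(y,x')=\int(k-k^0)\,dx$.

\textit{Third step: The support.} We approximate $\tilde v$ in $W^1_1(Q^*)$ by smooth functions and use \eqref{segment}. This shows that for a.e.\ $(x,y)\in Q^*\times Q^*$ the inequality
\begin{align*}
 |\tilde v(\zeta)-\tilde v(x)|\leq G(x,y)
\end{align*}
holds for $\zeta=y$ and for almost every point $\zeta$ of the segment. Averaging over $y$ gives $\tilde v(x)\leq\tilde v_{Q^*}+\Gamma(x)$. So $\tilde v\leq\frac12$ a.e.\ on $\{x\in Q^*:\theta(x)>0\}$, and $\mu_{v,z}$ vanishes a.e.\ outside $E(v)$.

If $k(x,y,x')>0$, then the three points lie in the convex set $Q^*\cap Q'^*$, and $\theta(x)>0$ and $G(x,y)<\frac12$. For almost all such triples we therefore have $v\leq\tilde v<1$ a.e.\ on the first segment. In the same way $v'<1$ a.e.\ on the second one. This proves (ii).

\textit{Fourth step: Differences.} Let $B$ be the ball of radius $100n$ around the centre of $Q$. For a symmetric function $S\geq0$ on $\R^{2n}$ put $\bar S(x)=\int_BS(x,y)\,dy$ and
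\begin{align*}
 \mathcal AS(x,y)=1_{B\times B}(x,y)\Big(S(x,y)+\bar S(x)+\bar S(y)+\int_B\bar S\Big).
\end{align*}
We use this for $S=G+G'$ and for $S_a=|a|S+|\Delta_aG|+|\Delta_aG'|$, where $|a|<1$. We claim
\begin{align}\label{diff}
 |k_i|\lesssim\mathcal AS,\qquad|\Delta_ak_i|\lesssim\mathcal AS_a,\qquad i=1,2.
\end{align}
Only points within distance $1$ of $2Q\cup2Q'$ matter. For these we have
\begin{gather*}
 \Gamma+\Gamma'\lesssim\bar S,\qquad|\Delta_a\Gamma|+|\Delta_a\Gamma'|\lesssim\bar S_a,\qquad(1-\kappa)+(1-\kappa')\lesssim\int_B\bar S,\\
 1-\Theta(x,x')\lesssim\bar S(x)+\bar S(x'),\qquad|\Delta_a\Theta(x,x')|\lesssim\bar S_a(x)+\bar S_a(x').
\end{gather*}
For the last estimate, write $1-\Theta=\int\ph_{Q,z}\,(1-\chi(G)\chi(G'))\,dy$ and substitute $y+a$ for $y$ in the translated integral. The function $\Psi$ is a product of factors with values in $[0,2]$. Each of them is a Lipschitz function of one of the quantities $\Gamma$, $\Gamma'$, $G$, $G'$, $1-\kappa$, $1-\kappa'$, $1-\Theta$, and equals $1$ when that quantity is zero. Since $k^0$ is smooth, it follows that
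\begin{align*}
 |\Delta_a(k^0(\Psi-1))|\lesssim S_a(x,y)+S_a(x',y)+\bar S_a(x)+\bar S_a(x')+\int_B\bar S_a.
\end{align*}
The same bound with $S$ in place of $S_a$ holds for $|k^0(\Psi-1)|$. Integration over $x'$ or $x$ gives \eqref{diff}.

\textit{Fifth step: Proof of (iii).} Let $N=[v]_{1,Q^*}+[v']_{1,Q'^*}$. First let $p=2$ and $R_0=200n$. The operator $\mathcal A$ is bounded on $L_2(B\times B)$, and $|a|^{1-n}$ is integrable over $|a|<1$. So \eqref{diff} and Lemmas \ref{half} and \ref{majorant} give
\begin{align*}
 \|Yk_i|W^1_2(\R^n)\|\lesssim\|k_i|\Hh\|\lesssim\|Xh|\Hh\|+\|Xh'|\Hh\|\lesssim N.
\end{align*}
Now let $p>2$. If a kernel satisfies $|\tilde k|\leq\mathcal A(Xf)$ with $f\geq0$, then the second line of \eqref{Yform} and \eqref{segment} show
\begin{align*}
 |Y\tilde k|\lesssim1_B\Big(If+I(1_BIf)+\int_BIf\Big).
\end{align*}
As $I$ is bounded on $L_p(B)$, this implies $\|Y\tilde k|L_p(\R^n)\|\lesssim\|If|L_p(\R^n)\|$. We have $S\leq Xf_a$ and $S_a\leq|a|Xf_a$ with
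\begin{align*}
 f_a=h+h'+\int_0^1(|\nabla h|+|\nabla h'|)(\cdot+\tau a)\,d\tau,
\end{align*}
and $\|If_a|L_p(\R^n)\|\lesssim N$ by Lemma \ref{majorant}. Hence $\|Yk_i|L_p(\R^n)\|\lesssim N$ and $\|\Delta_aYk_i|L_p(\R^n)\|\lesssim|a|N$. In both cases (iii) follows from \eqref{WminusW0}.

The continuity of $\mu_{v,z}$ is clear. The kernel $k$, and with it $W$, depends continuously on $(z,z')$ in $L_1$. Together with the bound (iii) this gives the weak continuity in $W^1_p$.
\end{proof}

\subsection{A Hardy inequality for arbitrary domains}
Let $\Om$ be a domain and $0\neq u\in\Wo^1_p(\Om)^n$. Then $U:=|u|$ belongs to $\Wo^1_p(\Om)$. We put $g:=|\nabla U|$ and, for $Q\in\Dy$,
\begin{align*}
 m(Q):=\sup\{\langle g\rangle_{R,r}:R\text{ a cube},\ R\supset Q\}\in(0,\infty).
\end{align*}
Let $P,Q\in\Dy$ with $\ell_P\leq2\ell_Q$ and $32P\cap32Q\neq\emptyset$. Then
\begin{align}\label{compare}
 m(Q)\lesssim m(P)\qquad\text{and}\qquad|U_Q-U_P|\lesssim\ell_Q\,m(P).
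\end{align}
Indeed, a fixed multiple of any cube $R\supset Q$ contains $P$. The second estimate is Poincar\'e's inequality, applied to $P,2P,4P,\ldots$ up to the first of these cubes which contains $Q$. Furthermore,
\beg\label{max}\end{document}
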